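\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{{\bf Z}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\RR}{{\bf R}}
\newcommand{\CC}{{\bf C}}
\newcommand{\FF}{{\bf F}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Aff}{{\bf A}}
\newcommand{\TT}{{\bf T}}
\newcommand{\Ql}{{\QQ_\ell}}
\newcommand{\Qlb}{{\overline{\QQ}_\ell}}
\newcommand{\Fb}{\overline{\FF}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\pf}{\medskip\noindent{\bf Proof.}\ \ }

\begin{document}

\title{Cyclic algebras on K3 surfaces and on rational surfaces}
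\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every central division algebra over $\Fb_2(x,y)$ is cyclic.
The same holds over the function field of any supersingular K3 surface
over $\Fb_2$. We also show that the Brauer classes of order prime to $2p$
on an elliptic surface over $\Fb_p$ with a multiplicative fiber are cyclic.
Finally we prove that all Brauer classes on a complex elliptic surface with
constant $j$-invariant are cyclic.
\end{abstract}

\maketitle

The most concrete description one can hope for of a Brauer class of order
$n$ on a surface is as a cyclic algebra of degree $n$ over the function
field. If $n$ is prime to the characteristic, this is a symbol $(a,b)_n$,
so the class is given by two rational functions. For classes of order two
on an elliptic K3 surface, van Geemen \cite{vG} obtains such a symbol from
the genus one fibration attached to the class. We are interested in classes
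of arbitrary order.

Let $K$ be the function field of a surface over an algebraically closed
field. By a theorem of de Jong (\cite{dJ}, see \cite{dJS}, \cite{Li} for
arbitrary characteristic), a class of order $n$ in $Br(K)$ is represented
by a division algebra of degree $n$. It is a well-known problem whether this
algebra is always cyclic (see \cite{ABGV} for a survey of cyclicity
problems). Division algebras of degree $2$ and $3$ are cyclic over any
field, and Belmans and Van den Bergh \cite{BV} recently proved this in
degree $5$. For a prime $\ell$ different from the characteristic, a class of
order $\ell$ in $Br(K)$ is a sum of at most $\ell-1$ symbols \cite{Ma}.
Cyclicity in all degrees is known for germs of complex surfaces \cite{FS}.
To our knowledge it was not known for any function field of a surface.

Our main result is Theorem \ref{main}: {\em every central division algebra
over $\Fb_2(x,y)$, or over a finite purely inseparable extension of this
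field, is cyclic.} There is no restriction on the degree or on the
ramification. The theorem applies in particular to the function fields of all
supersingular K3 surfaces over $\Fb_2$.

To split a class of odd order $n$ we use covers of degree $n$ with dihedral
monodromy, which suffices by a theorem of Rowen and Saltman \cite{RS1}.
As in \cite{dJ} and \cite{Be}, we move the cover until a lift of the Brauer
class becomes algebraic. We make the relevant cohomology a sum of
orthogonal spaces of odd dimension, so that Frobenius is forced to have
fixed vectors, and we use monodromy to put such a vector in the right place.
Heegner points then show that it is algebraic. Forcing rank by a sign in a
dihedral extension is familiar from \cite{MR}, and Heegner points were used
to split genus one curves in \cite{CW}. The monodromy is found with Katz'
method of moments \cite{K2}. The deepest results we quote are the
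Gross-Zagier formula over function fields, in the form proved by Qiu
\cite{Q}, and a theorem of Guralnick and Tiep \cite{GT}.

In section \ref{basic} we recall some basic facts. Section \ref{wild} deals
with classes of $p$-power order in characteristic $p\leq 5$. The method for
classes of odd order is set up in section \ref{tors}, and in section
\ref{ell} we apply it to elliptic fibrations. In section \ref{rm} we study
a family of curves with real multiplication in characteristic two. These
curves allow us to handle arbitrary ramification, and in section \ref{rat}
we prove the main result. In the last section we prove, by a different
argument, that all Brauer classes are cyclic on a nine dimensional family of
complex K3 surfaces. We do not settle the problem for the general complex
K3 surface, nor for $\CC(x,y)$.

\section{Brauer groups and cyclic algebras}\label{basic}

\subsection{Cyclic classes}\label{cyc}
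We call a class of order $n$ in $Br(K)$ {\em cyclic} if it is represented by
a cyclic algebra of degree $n$. As the order divides the index, that algebra
is the division algebra in the class. A sum of cyclic classes of coprime
orders is cyclic, so it suffices to consider classes of prime power order.

Assume that $K$ contains an algebraically closed field $k$ whose
characteristic does not divide $n$. The cyclic algebras of degree $n$ are
then the symbols $(a,b)_n$. They are bilinear, $(a,1-a)_n=(a,a)_n=0$, and a
class is split by $K(a^{1/n})$ iff it equals $(a,b)_n$ for some $b$. For a
finite separable extension $K'/K$, $a\in K$ and $b\in K'$ one has
${\rm cor}(a,b)_n=(a,N_{K'/K}b)_n$ (see \cite{GS}).

\subsection{Fibered surfaces}\label{fib}
Let $B$ be a smooth projective curve over $k$, let $F=k(B)$ and let $F_b$ be
its completion at $b\in B$. These fields have trivial Brauer group. Thus,
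if $Y$ is a smooth projective curve over one of them, with a rational point
and with Jacobian $J$, there is an isomorphism
$$
Br(Y)\cong H^1(F,J),\qquad\mbox{resp.}\qquad Br(Y)\cong H^1(F_b,J),
$$
which is compatible with extensions of the base field. An elliptic surface
$X\rightarrow B$ is always assumed to have a section. If $E$ is its generic
fiber, $Br(X)$ consists of the classes in $H^1(F,E)$ which are trivial over
each $F_b$ (\cite{G}, III, \S 4).

\subsection{Inseparable extensions}\label{insep}
Let $\ell$ be a prime different from the characteristic $p>0$. A purely
inseparable extension does not change $\ell$-adic cohomology, the
$\ell$-primary part of the Brauer group, or the group
$J(F)\otimes\ZZ[1/p]$. A geometrically integral curve over an imperfect
field may acquire a smooth projective model only after such an extension.
We will use this model without further comment. Its Jacobian $J$ is then
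replaced by a Frobenius twist which is defined over the original field. This
changes $J$ by an isogeny of $p$-power degree.

\subsection{Dihedral covers}\label{dickson}
Let $n$ be odd and prime to the characteristic. The Dickson polynomial
$T=T_n$ is defined by
$$
T(z+z^{-1})=z^n+z^{-n}.
$$
The Galois closure of $T:\PP^1\rightarrow\PP^1$ is the $z$-line. Its group
is the dihedral group of order $2n$ generated by $\sigma(z)=\zeta_nz$ and
$\iota(z)=z^{-1}$. The inertia group over $\infty$ is
$\langle\sigma\rangle$, those over $\pm2$ have order two, and there is no
other ramification. This also holds in characteristic two.

The following lemma is a case of the theorem of Rowen and Saltman
\cite{RS1}. The proof by corestriction follows \cite{MT}.

\subsection{Lemma}\label{dih}
Let $\alpha\in Br(K)$ with $n\alpha=0$, and let $c\in K-k$. If $\alpha$ is
split by $K(t)$, where $T(t)=c$, then $\alpha$ is a symbol $(a,b)_n$.

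\pf
Let $z+z^{-1}=t$, $f=z^n$ and $K'=K(f)$, so $f+f^{-1}=c$. As $K'(f^{1/n})$
splits $\alpha$, we have $\alpha_{K'}=(f,g)_n$ for some $g$. We may assume
$K'\neq K$. Then $K'/K$ is separable of degree two and $Nf=1$. Write
$g=a_0+a_1f$ with $a_i\in K$. If $a_0a_1=0$, then
$2\alpha={\rm cor}(f,g)_n=0$. Otherwise $(-a_1f/a_0,g/a_0)_n=0$, hence
$$
(f,g)_n=(f,a_0)_n+(-a_0/a_1,g/a_0)_n,\qquad
2\alpha=(-a_0/a_1,N(g/a_0))_n.
$$
Since $n$ is odd, $\alpha$ is a multiple of $2\alpha$.
\qed

\section{Classes of $p$-power order in characteristic $p$}\label{wild}

\subsection{}
In characteristic $p$ a cyclic algebra of degree $p$ is an algebra $[a,e)$,
with generators $i,j$ and relations $i^p-i=a$, $j^p=e$, $ji=(i+1)j$. It is
split by adjoining $e^{1/p}$. It does not change if $e$ is multiplied by a
non-zero norm $N(i+u)=a+u^p-u$. By a theorem of Albert, a class of order
$p^r$ which is split by a simple purely inseparable extension of degree $p^r$
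is cyclic (\cite{A}, Chapter VII, or \cite{GS}, 9.1).

\subsection{Proposition}\label{ppart}
Let $K$ be the function field of a surface over an algebraically closed
field of characteristic $p\in\{2,3,5\}$. Then every class of $p$-power order
in $Br(K)$ is cyclic.

\pf
Over $K$, and over its finite extensions, a class of order $p$ has index
$p$ (\cite{dJS}, \cite{Li}). It is therefore cyclic. This is clear for
$p=2$, it is Wedderburn's theorem for $p=3$ and it is \cite{BV}, Theorem A,
for $p=5$.

We show by induction that a class $\alpha$ of order $p^r$ is split by a
simple purely inseparable extension of degree $p^r$. Let $r\geq2$ and let
$L=K(c)$ be such an extension, of degree $p^{r-1}$, which splits $p\alpha$.
The class $\alpha_L$ is non-zero, since $p^r$ does not divide $[L:K]$.
So $\alpha_L=[a,e)$ with $a,e\in L$. Every proper subfield of $L$ containing
$K$ lies in $L_0=K(c^p)$. The three elements
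$$
e,\qquad ea,\qquad e(a+c^p-c)
$$
cannot all lie in $L_0$, because $c\notin L_0$. Replacing $e$ by one of
them, we get $L=K(e)$. Then $K(e^{1/p})$ has degree $p^r$ and splits
$\alpha$.
\qed

\section{Torsors in families}\label{tors}

\subsection{}\label{MJ}
In this section $k=\Fb_p$, $F=k(B)$ and $\ell\neq p$ is a prime. We fix an
isomorphism $\Qlb\cong\CC$. Let $J$ be an abelian variety over $F$ with good
reduction on a dense open subset $j:U\hookrightarrow B$, and let $V_\ell J$
be its rational Tate module. We put
$$
M(J)=H^1(B,j_*V_\ell J)
={\rm im}\big(H^1_c(U,V_\ell J)\longrightarrow H^1(U,V_\ell J)\big).
$$
Kummer theory gives maps
$$
J(F)\otimes\Ql\stackrel{\kappa}{\longrightarrow}M(J)
\stackrel{\rho}{\longrightarrow}H^1(U,J[\ell^\infty])
\longrightarrow H^1(F,J)
$$
whose composition is zero. Thus to trivialize a torsor it suffices to lift
it to a vector in the image of $\kappa$. The kernel of $\rho$ is a
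lattice in $M(J)$.

\subsection{Lemma}\label{lift}
Let $\xi\in H^1(U,J[\ell^\infty])$ and let $\Sigma\subset B-U$ be non-empty.
Assume that $V_\ell J$ has no inertia invariants at the points of $\Sigma$,
and that the image of $\xi$ in $H^1(F_b,J)$ is zero for all
$b\notin\Sigma$. Then $\xi\in\rho(M(J))$.

\pf
Let $B'=B-\Sigma$, an affine curve. The group $J(F_b)$ has an
$\ell$-divisible subgroup of finite index, so $H^1(F_b,J[\ell^\infty])$
injects into $H^1(F_b,J)$. Hence $\xi\in H^1(B',j_*J[\ell^\infty])$.
With $\cT=j_*T_\ell J$, consider
$$
H^1(B',\cT)\otimes\Ql\longrightarrow H^1(B',\cT\otimes\Ql/\ZZ_\ell)
\longrightarrow H^1(B',j_*J[\ell^\infty]).
$$
The first map is surjective since $H^2(B',\cT)=0$. The second is surjective
since it is induced by a map of sheaves which is an isomorphism outside a
finite set. For $b\in\Sigma$ the inertia group has no cohomology with
coefficients in $V_\ell J$, so the group on the left is $M(J)$.
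\qed

\subsection{Families}\label{fam}
Let $B^0\subset B$ be a dense open subset and let $\cP$ be a finite
dimensional affine space of regular functions on $B^0$. We assume that
evaluation at any $16$ distinct points of $B^0$ maps $\cP$ onto $k^{16}$.
Let $\cJ$ be an abelian scheme over a dense open subset
$\cU\subset B\times\cP$ and let $\xi\in H^1(\cU,\cJ[\ell^\infty])$.
For general $h\in\cP$ we obtain an abelian variety $J_h$ over $F$ and a class
$\xi_h$. All of this is defined over a finite field $k_0$.

Let $\pi:\cU\rightarrow\cP$ be the projection. There is a dense open subset
$\cP^0$ on which the sheaves $R^i\pi_*\cJ[\ell]$ and $R^i\pi_!\cJ[\ell]$ are
locally constant and commute with base change (\cite{SGA}, Th.\ finitude,
1.9). The same then holds for all $\cJ[\ell^r]$. So the spaces $M(J_h)$ form
a lisse sheaf $\cM$ on $\cP^0$, and $\rho$ is a map from $\cM$ to the sheaf
$R^1\pi_*\cJ[\ell^\infty]$, of which $\xi$ is a global section. The sheaf
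$\cM$ is pure of weight zero \cite{De}. We denote by $\phi_h$ the Frobenius
at a point $h$.

We call the family {\em good} if there is a decomposition
$\cM\otimes\Qlb=\cM_1\oplus\ldots\oplus\cM_s$ over $k_0$ in which each
$\cM_i$ has odd rank, at least $5$, and carries a non-degenerate symmetric
form with values in $\Qlb$, and if moreover the following holds. For each
finite extension $k_1$ of $k_0$, with $q$ elements, there are functions
$\tau_i:B^0(k_1)\times k_1\rightarrow\RR$, bounded independently of $k_1$,
such that:
\begin{enumerate}
\item[(a)] ${\rm tr}(\phi_h|\cM_i)=-q^{-1/2}\sum_x\tau_i(x,h(x))+O(q^{-1/2})$,
uniformly in $h\in\cP^0(k_1)$;
\item[(b)] $\sum_{a\in k_1}\tau_i(x,a)=0$ for each $x\in B^0(k_1)$;
\item[(c)] $q^{-2}\sum_{x,a}\tau_i(x,a)\tau_j(x,a)\rightarrow\delta_{ij}$
as $q\rightarrow\infty$.
\end{enumerate}

\subsection{Lemma}\label{mono}
For a good family, the identity component $G^0$ of the Zariski closure $G$
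of the geometric monodromy group of $\cM$ is, over $\Qlb$, the product of
the groups $SO(\cM_i)$.

\pf
Let $X_i(h)=-q^{-1/2}\sum_x\tau_i(x,h(x))$, for $h$ uniformly distributed
in $\cP(k_1)$. Expand the mean of $X_{i_1}\cdots X_{i_d}$, with $d\leq16$,
as a sum over $d$-tuples $(x_1,\ldots,x_d)$. The values of $h$ at distinct
points of such a tuple are independent and uniformly distributed. By (b), a
tuple in which some point occurs exactly once contributes zero. The remaining
tuples in which some point occurs at least three times contribute
$O(q^{-1/2})$ in total. So, by (c), the mean tends to the number of ways to
divide $\{1,\ldots,d\}$ into pairs $\{a,b\}$ with $i_a=i_b$.

In particular the moments of degree at most $16$ are bounded. The proportion
of points outside $\cP^0$ is $O(q^{-1})$, so by Cauchy-Schwarz these points
do not affect the limits for $d\leq8$. By (a) and Deligne's estimates
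\cite{De}, the mean is then, up to $o(1)$, the trace of Frobenius on the
$G$-coinvariants of $\cM_{i_1}\otimes\ldots\otimes\cM_{i_d}$. The
eigenvalues have absolute value one, so the limit, which exists, is the
dimension of this space. As $G^0$ is semisimple (\cite{De}, 1.3.9 and
3.4.1), we find
$$
\dim(\cM_i^{\otimes8})^G=105,\qquad
\dim(\cM_i^{\otimes2}\otimes\cM_j^{\otimes2})^G=1\quad(i\neq j).
$$

A reductive subgroup of $O(N)$, $N\geq5$, which has only $105$ independent
invariants in the eighth tensor power, as $O(N)$ does, contains $SO(N)$
(\cite{GT}, Theorem 1.4). Thus ${\rm Lie}\,G$ maps onto each of the simple
Lie algebras $\mathfrak{so}(\cM_i)$. If it did not map onto
$\mathfrak{so}(\cM_i)\oplus\mathfrak{so}(\cM_j)$, its image would be the
graph of a $G$-isomorphism $\wedge^2\cM_i\cong\wedge^2\cM_j$. This would be
a second invariant in $\cM_i^{\otimes2}\otimes\cM_j^{\otimes2}$. Finally, a
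subalgebra of a product of simple Lie algebras which maps onto each product
of two factors is the whole product.
\qed

\subsection{Proposition}\label{steer}
Consider a good family such that $\xi_h\in\rho(M(J_h))$ for general $h$.
Then every dense open subset of $\cP^0$ contains a closed point $h$ such that:
\begin{enumerate}
\item[i)] on each $\cM_i$, the eigenvalue $1$ of $\phi_h^4$ has algebraic
multiplicity one;
\item[ii)] $\xi_h=\rho(v)$ for a vector $v\in M(J_h)$ fixed by $\phi_h$.
\end{enumerate}
If the image of $\kappa\otimes\Qlb$ contains a non-zero $\phi_h^4$-fixed
vector of each $\cM_i$, then the image of $\xi_h$ in $H^1(F,J_h)$ is zero.

\pf
Shrink $\cP^0$ to the given subset and let $M$ be the stalk of $\cM$ at a
general base point $h_0$. The set $\Omega=\rho^{-1}(\xi_{h_0})$ is non-empty
and $\ell$-adically open in $M$. Hence it contains a vector $v_0$ whose
components in the $\cM_i$ are all non-isotropic.

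Let $\Gamma\subset GL(M)$ be the arithmetic monodromy group. It lies in
$\prod O(\cM_i)$, so $\Gamma^0=\Gamma\cap G^0(\Ql)$ is open in $\Gamma$.
Being a compact Zariski dense subgroup of a semisimple group, $\Gamma^0$ is
also open in $G^0(\Ql)$. The stabilizer of $v_0$ in $G^0$ is defined over
$\Ql$, and by Lemma \ref{mono} it is geometrically a product of special
orthogonal groups of even dimensional spaces. Its intersection with
$\Gamma^0$ is open in it, hence Zariski dense. So there is a
$g_0\in\Gamma^0$ which fixes $v_0$ and is such that $1$ is a simple
eigenvalue of $g_0^4$ on each $\cM_i$.

Every $g\in\Gamma^0$ has the eigenvalue $1$ on each $\cM_i$, because the
rank is odd. For $g$ close to $g_0$ it follows that $1$ is a simple
eigenvalue of $g^4$ on each $\cM_i$. The spectral projector $e_g$ onto the
fixed space of $g$ is defined over $\Ql$ and depends continuously on such
$g$. Since $e_{g_0}v_0=v_0$, we have $e_gv_0\in\Omega$ for $g$ in a
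neighborhood of $g_0$. By Chebotarev's theorem this neighborhood contains
the Frobenius of a closed point $h$, for some path from $h_0$ to $h$.
Transport along the path commutes with $\rho$ and maps $\xi_{h_0}$ to
$\xi_h$. This proves i) and ii). Under the last hypothesis $v$ lies in the
image of $\kappa$, and we apply \ref{MJ}.
\qed

\subsection{Heegner points}\label{GZ}
We will verify the last hypothesis with the following consequence of the
Gross-Zagier formula.

Let $L$ be a global function field, of any characteristic. Let $J$ be an
abelian variety over $L$ with real multiplication by a field $R$ of degree
$\dim J$, and with split totally toric reduction at a place $\infty$. Let
$L'/L$ be a separable quadratic extension in which $\infty$ does not split.
Let $\omega$ be an id\`ele class character of $L'$ of finite order which is
trivial on the id\`eles of $L$ and on $L_\infty'^*$. {\em If, for an
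embedding $R\hookrightarrow\CC$, the corresponding $L$-function
$L(J_{L'},\omega,s)$ has a simple zero at $s=1$, then $\omega$ occurs in
$J(L'^{ab})\otimes\CC$.} In particular, if $\omega=1$ then $J(L')$ has a
point of infinite order.

Indeed, the embedding determines a cuspidal representation of $PGL_2$ over
$L$ which is Steinberg at $\infty$. The local root numbers select an
incoherent quaternion algebra, ramified at $\infty$, for which the local
toric functionals are non-zero. By \cite{Dr}, \cite{LRS} and the isogeny
theorem (\cite{MB}, XII.2.5), $J$ is, up to isogeny, a factor of the Jacobian
of a modular curve for this algebra. The main theorem of \cite{Q} expresses
the height of the resulting Heegner point as a non-zero multiple of
$L'(J_{L'},\omega,1)$.

In our applications $V_\ell J$ has no geometric invariants. Then $\kappa$ is
injective, and the points defined over a given constant field give vectors
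fixed by the Frobenius of that field. The order of vanishing at $s=1$ of the
$L$-function of a summand of $M(J)\otimes\Qlb$ is the multiplicity of $1$ as
an eigenvalue of Frobenius on it.

\section{Brauer groups of elliptic fibrations}\label{ell}

\subsection{}
We first apply the method to the Brauer group of an elliptic surface, for
example an elliptic K3 surface. In this case the dihedral cover is pulled
back from the base curve.

\subsection{Theorem}\label{thmell}
Let $X\rightarrow B$ be an elliptic surface over $\Fb_p$ which has a fiber
of multiplicative type. Then every class in $Br(X)$ of order prime to $2p$
is cyclic.

\pf
Let $\alpha$ have order $n=\ell^r$, with $\ell\neq2,p$. Let $E$ be the
generic fiber and let $b_0\in B$ be a point with multiplicative fiber.
Choose a reduced divisor $D$ of large degree on $B$, over which the fibers
are smooth, and put
$$
\cP=\{h\in H^0(B,\cO(D)):\;h(b_0)=2\}.
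$$
Lift $\alpha\in H^1(F,E)$ to $\xi\in H^1(B^0,E[n])$, where $B^0$ avoids $D$
and the singular fibers. For $h\in\cP$ let
$$
F_h=F[t]/(T(t)-h),\qquad
J_h=\ker\big({\rm tr}:{\rm Res}_{F_h/F}E\longrightarrow E\big).
$$
The $J_h$ form an abelian scheme over the set of $(x,h)\in B^0\times\cP$
with $h(x)\neq\pm2$. Since $E[n]\subset J_h$, we can view $\xi$ as a class
as in \ref{fam}. Its image in $H^1(F,{\rm Res}\,E)=H^1(F_h,E)$ is the
restriction of $\alpha$. By Lemma \ref{dih} it suffices to find a
non-constant $h$ for which $\xi_h$ is zero in $H^1(F,J_h)$.

We have $T_*\Qlb=\Qlb\oplus\bigoplus_\chi\cR_\chi$. Here $\chi$ runs over the
non-trivial characters of $\langle\sigma\rangle$ up to inversion, and
$\cR_\chi$ is the irreducible orthogonal sheaf of rank two induced by
$\chi$. So $V_\ell J_h\otimes\Qlb$ is the sum of the symplectic sheaves
$V_\ell E\otimes h^*\cR_\chi$, and $\cM\otimes\Qlb$ is the sum of
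corresponding orthogonal sheaves $\cM_\chi$.

Let $h$ be general. It has simple poles along $D$, so $V_\ell J_h$ has no
inertia invariants there. At any other point $b$ the inertia group of the
dihedral cover has order at most two. Hence $F_h$ has a place of degree one
over $b$, the trace has a section over $F_b$, and $H^1(F_b,J_h)$ injects into
$H^1(F_b,{\rm Res}\,E)$. As $\alpha$ is locally trivial, Lemma \ref{lift}
applies with $\Sigma=D$.

The rank of $\cM_\chi$ is $4(2g(B)-2)$ plus the sum of the Artin conductors
of $V_\ell E\otimes h^*\cR_\chi$. Each point of $D$ contributes $4$, so the
rank is large. At any $b\neq b_0$ one of the two factors is unramified, so
the conductor is even. The function $h-2$ has a simple zero at $b_0$. Thus
the quadratic extension $F'=F(f)$, $f+f^{-1}=h$, is ramified at $b_0$. (For
$p=2$ it is the Artin-Schreier extension defined by $1/h$.) The inertia at
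$b_0$ acts on $h^*\cR_\chi$ as $1\oplus\epsilon$, with $\epsilon$ ramified, so
the conductor at $b_0$ is $1+2a(\epsilon)$. Therefore $\cM_\chi$ has odd rank.

Let $a_x$ be the trace of Frobenius on $H^1$ of the fiber over $x$, let
$r_\chi$ be the trace function of $\cR_\chi$ on $\Aff^1$, and put
$\tau_\chi(x,a)=q^{-1/2}a_xr_\chi(a)$. Condition (a) is the trace formula.
Condition (b) holds because $T$ is a finite map $\Aff^1\rightarrow\Aff^1$, so
that $H^*_c(\Aff^1,\cR_\chi)=0$. Condition (c) follows from the
orthogonality relations, as $V_\ell E$ is geometrically irreducible and the
$\cR_\chi$ are geometrically irreducible and pairwise distinct. So the family
is good.

We may assume that $k_0$ contains $\zeta_n$ and that over $k_0$ the point
$b_0$ is rational and its fiber is split. Take $h$ as in Proposition
\ref{steer}, with residue field $k_1$. The $L$-function of $\cM_\chi$ is the
$L$-function of $E$ over $L'=k_1(B)(f)$, twisted by $\chi$, and it has a
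simple zero. The extension $L'(z)/k_1(B)$ is dihedral and $n$ is odd, so
$\chi$ is trivial on the id\`eles of $k_1(B)$. The decomposition group at
$b_0$ normalizes a reflection, hence it has order two, and $\chi$ is trivial
at the place over $b_0$. By \ref{GZ}, $\chi$ occurs in
$E(L'(z))\otimes\CC$, and therefore so does the induced representation. This
gives a non-zero fixed vector of $\cM_\chi$ in the image of
$\kappa\otimes\Qlb$, for each $\chi$. Proposition \ref{steer} now finishes
the proof.
\qed

\subsection{Corollary}
Let $X$ be as in Theorem \ref{thmell}. If $p=2$, every class in $Br(X)$ is
cyclic. If $p=3$ or $5$, every class of odd order is cyclic.

\pf
Combine the theorem with Proposition \ref{ppart}.
\qed

\section{Curves with real multiplication in characteristic two}\label{rm}

\subsection{}\label{Cu}
A cover which splits a ramified class will in general have fibers of large
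genus, whereas \ref{GZ} only applies to Galois representations of rank two.
We will construct covers whose Jacobians decompose into those of the
following curves.

Let $p=2$, let $n>1$ be odd, and for $u\neq0,1$ let $\cC_u$ be the smooth
projective curve defined by
$$
\cC_u:\qquad s^2+s=u/T(t).
$$
These are analogues of the curves studied in \cite{TTV} and \cite{Da}.
Putting $t=z+z^{-1}$ and $w=1/(z^n+1)$, we get $1/T(t)=w^2+w$. Thus $\cC_u$
is the quotient by $\iota$ of the curve
$$
Z_u:\qquad s^2+s=u(w^2+w),\qquad z^n=(w+1)/w.
$$
The correspondence $\sigma+\sigma^{-1}$ on $Z_u$ induces a self-adjoint
endomorphism of the Jacobian $J(\cC_u)$. We work over a finite field
containing $\zeta_n$.

\subsection{Lemma}\label{H}
The local system $H^1(\cC_u,\Qlb)$ on $\PP^1-\{0,1,\infty\}$ is a direct sum
of sheaves $\cH_\chi$, where $\chi$ runs over the non-trivial characters of
$\langle\sigma\rangle$ up to inversion, and $\sigma+\sigma^{-1}$ acts on
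$\cH_\chi$ as $\chi(\sigma)+\chi(\sigma)^{-1}$. Moreover:
\begin{enumerate}
\item[i)] $\cH_\chi$ is symplectic of rank two, pure of weight one and
geometrically irreducible.
\item[ii)] The local monodromy at $0$ and at $1$ is unipotent and non-trivial.
At $\infty$ it is the sum of the tame characters $\chi$ and $\chi^{-1}$.
\item[iii)] $H^*(\PP^1,j_*\cH_\chi)=0$.
\end{enumerate}

\pf
Let $\cF_\chi$ be the Kummer sheaf $\cL_{\chi((w+1)/w)}$, extended by zero to
the affine $w$-line, and let $\psi$ be the non-trivial character of $\FF_2$.
The quotient of $Z_u$ by $s\mapsto s+1$ is rational. So is its quotient by
$\sigma$, because
$$
\cL_{\psi(u(w^2+w))}\cong\cL_{\psi(vw)},\qquad v=u+\sqrt u.
$$
Hence $H^1(Z_u)$ is the sum, over all $\chi\neq1$, of the spaces
$H^1_c(\Aff^1,\cF_\chi\otimes\cL_{\psi(vw)})$. These are the stalks at $v$ of
the Fourier transforms $\cK_\chi$ of the $\cF_\chi$. The involution $\iota$
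interchanges $\chi$ and $\chi^{-1}$, which gives the decomposition of
$H^1(\cC_u)$. The summands are symplectic, since they are the eigenspaces of
a self-adjoint operator. The pull-back of $\cH_\chi$ by $u\mapsto u^2$ is the
pull-back of $\cK_\chi$ by $u\mapsto u^2+u$.

We use the standard properties of the Fourier transform (\cite{La},
\cite{K1}, 7.3 and 7.4). The sheaf $\cK_\chi$ is lisse of rank two on
$\Aff^1-\{0\}$ and it is the direct image of its restriction to this set. Its
stalk $H^1_c(\Aff^1,\cF_\chi)$ at $0$ has dimension one. The map
$u\mapsto u^2+u$ is \'etale, so the inertia groups of $\cH_\chi$ at $0$ and
$1$ fix exactly a line. They lie in $SL_2$, hence they are unipotent. By
stationary phase, the local monodromy of $\cK_\chi$ at $\infty$ is
$\cL_{\chi^{\pm1}(v)}\oplus(\cL_{\chi^{\mp1}(v)}\otimes\cL_{\psi(v)})$.
The substitution $v=u^2+u$ trivializes $\cL_{\psi(v)}$, and this proves ii).

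A pure sheaf is geometrically semisimple, so the non-trivial unipotent
monodromy forces irreducibility. Finally, the Euler characteristic of
$j_*\cH_\chi$ is $4-(1+1+2)=0$ and $H^0=H^2=0$.
\qed

\subsection{}\label{Jd}
It follows that $J(\cC_u)$ is isogenous to a product of abelian varieties
$J_d(u)$, one for each divisor $d>1$ of $n$. The variety $J_d(u)$ has
dimension $\varphi(d)/2$ and real multiplication by
$\QQ(\zeta_d+\zeta_d^{-1})$. It has totally toric reduction at $u=0$ and
$u=1$. Frobenius acts on the character group of the torus by a root of unity
in this real field, so the torus splits over a quadratic extension of the
residue field.

\section{Rational surfaces and double planes in characteristic two}\label{rat}

\subsection{}
In this section $k=\Fb_2$, $K=k(x,y)$, and $\alpha\in Br(K)$ has order
$n=\ell^r>1$, with $\ell$ odd. We write $F=k(x)$ and $B=\PP^1$, and we view
$\alpha$ as a ramified class on the $y$-line over $F$. The first step is to
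choose the generators $x$ and $y$ of $K$ well.

\subsection{Lemma}\label{ruling}
One can choose $x$, $y$ and a non-empty finite set $\Sigma\subset B$ such that:
\begin{enumerate}
\item[i)] the points of $\PP^1(\bar F)$ where $\alpha$ ramifies are elements
$y_1,\ldots,y_N$ of $F^{sep}$;
\item[ii)] $\alpha$ is trivial over $F_b(y)$ for all $b\notin\Sigma$;
\item[iii)] for $b\in\Sigma$, the $\FF_2$-span $W$ of the $y_i$ lies in the
valuation ring of $F_b$, and at most one non-zero element of $W$ is not a unit.
\end{enumerate}

\pf
On a smooth projective model of $K$, the class $\alpha$ has a residue in
$k(D)^*/k(D)^{*n}$ along each irreducible curve $D$. Let $\Delta$ be the
union of the curves with non-trivial residue. We call a point of the surface
{\em bad} if it is the image of a point of the normalization of $\Delta$
where the valuation of the residue is not divisible by $n$. There are
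finitely many bad points. By purity, the ramification curve on a blow up lies
in the total transform of $\Delta$. So, after finitely many blow ups in bad
points, $\Delta$ has normal crossings at all bad points.

We can achieve this on $\PP^2$. Instead of blowing up a bad point $P$, apply
the quadratic transformation centered at $P$ and at two general points. On the
blow up in these three points, neither the two extra exceptional curves nor
the three curves which are to be contracted contain a bad point. Thus near
its bad points the new plane is isomorphic to the blow up in $P$.

Now let $x$ be the parameter of a general pencil of conics. The generic
fiber is a projective line over $F$. The general member is transversal to
$\Delta$, so the ramification points are separable over $F$. The member
through a bad point $P$ is a general conic through $P$. Such conics form a
very ample system on the blow up in $P$. Hence this member is smooth,
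transversal to each branch of $\Delta$, and contains no singular point of
$\Delta$ other than $P$. Let $\Sigma$ consist of the members through the bad
points and one general member.

If $b\notin\Sigma$, the residues of $\alpha$ become $n$-th powers in the
completions at all points over $b$. So $\alpha$ is unramified on the
projective line over $F_b$, and it is trivial because $Br(F_b)=0$.

If $b\in\Sigma$, the $N$ ramification points are rational over $F_b$. Their
reductions on the smooth fiber over $b$ are distinct, except possibly for one
pair. For distinct $c_1,\ldots,c_m\in k$ and general $c\in k$, the elements
$1/(c_i-c)$ are linearly independent over $\FF_2$. By weak approximation for
$PGL_2$, we can therefore choose $y$ such that, for each $b\in\Sigma$, it is a
coordinate on the fiber in which the distinct reductions are finite and
independent over $\FF_2$. This gives i) and iii).
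\qed

\subsection{The covers}\label{Yh}
The finite group $W$ is stable under Galois, so
$A(y)=\prod_{w\in W}(y+w)$ is a separable additive polynomial with
coefficients in $F$. For $h\in F^*$ we consider the curve
$$
Y_h:\qquad A(y)\,T(t)=h
$$
over $F$. It is a cover of degree $n$ of the $y$-line, totally ramified over
each point of $W$. So it is geometrically connected, it has a rational point
over $y=0$, and the pull-back of $\alpha$ to $Y_h$ is unramified. Let $J_h$
be its Jacobian.

Geometrically, $Y_h$ is also a Galois cover of the $t$-line with group $W$.
For a non-zero linear form $\lambda:W\rightarrow\FF_2$ put
$$
c_\lambda=\prod_{\lambda(w)=1}w,\qquad \gamma_\lambda=c_\lambda^{-2},\qquad
s_\lambda=c_\lambda^{-1}\prod_{\lambda(w)=0}(y+w).
$$
Then $s_\lambda$ is additive, it restricts to $\lambda$ on $W$, and
$s_\lambda^2+s_\lambda=\gamma_\lambda A(y)$. This identity shows that the
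$\gamma_\lambda$ are distinct, and that
$$
Y_h/\ker\lambda=\cC_{\gamma_\lambda h}.
$$

Let $C=C_1\sqcup\ldots\sqcup C_m\rightarrow B$ be the smooth projective cover
defined by the Galois set of non-zero linear forms on $W$. The
$\gamma_\lambda$ define a rational function $\gamma$ on $C$, and we write
$u=\gamma h$. Decomposing $H^1(Y_h)$ under $W$, we find an isogeny
$$
J_h\sim\prod_{i=1}^m\ \prod_{d|n,\,d>1}{\rm Res}_{k(C_i)/F}\,J_d(u),
$$
for any $h$ such that $u$ is non-constant on each $C_i$. Therefore
$$
M(J_h)\otimes\Qlb=\bigoplus_{i,\chi}M_{i,\chi},\qquad
M_{i,\chi}=H^1\big(C_i,j_*u^*\cH_\chi(1)\big),
$$
and each $M_{i,\chi}$ is an orthogonal space.

\subsection{The parameter space}\label{P}
Let $S\supset\Sigma$ be a finite subset of $B$ outside of which
$C\rightarrow B$ is \'etale and $\gamma$ takes distinct, finite, non-zero
values on each fiber. For $b\in S$ we choose a large integer $m_b$, such that
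$u$ has a pole at every point over $b$ when $h$ has a pole of order $m_b$
at $b$.

For $b\in\Sigma$ we require in addition that the orders of all these poles are
prime to $\ell$. This is possible. By Lemma \ref{ruling} iii), $C$ is \'etale
over $b$ and the valuations of the $\gamma_\lambda$ at $b$ take at most two
values, while $\ell\geq3$.

Next we choose points $P_i\in C_i$ which lie over distinct points
$b_i\in B-S$. For each $i$ we fix a $2$-jet at $b_i$ such that $u+1$ has a
zero of order exactly two at $P_i$ when $h$ has this jet. Let
$$
\cP=\Big\{h\in H^0\big(B,\cO(\textstyle\sum_{b\in S}m_bb)\big):\;
h\ \mbox{has the fixed jets at}\ b_1,\ldots,b_m\Big\}
$$
and $B^0=B-S-\{b_1,\ldots,b_m\}$. As the $m_b$ are large, $\cP$ maps onto the
functions on any subscheme of length $16$ of $B^0$.

\subsection{Proposition}\label{odd}
There is a non-zero $h\in\cP$ such that $\alpha$ is trivial on $Y_h$.

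\pf
Over a dense open subset $\cU\subset B\times\cP$ the curves $Y_h$ form a
smooth projective family $\cY$ with a section (cf.\ \ref{insep}). Let $\cJ$ be
its Jacobian. After shrinking $\cU$, the class $\alpha$ lies in $Br(\cY)$ and
we lift it to $H^2(\cY,\mu_n)$. The section splits the Leray spectral
sequence, and we let $\xi$ be the component of the lift in
$H^1(\cU,\cJ[n])$. For general $h$, the image of $\xi_h$ in $H^1(F,J_h)$
corresponds under \ref{fib} to the pull-back of $\alpha$ to $Y_h$.

Let $h$ be general. By Lemma \ref{ruling} ii), $\xi_h$ is trivial in
$H^1(F_b,J_h)$ for $b\notin\Sigma$. At $b\in\Sigma$ the inertia acts on
$V_\ell J_h$ through characters $\chi^{\pm e}$, where $e$ is the order of a
pole of $u$ (Lemma \ref{H}). These are non-trivial, since $e$ is prime to
$\ell$. Thus $\xi_h\in\rho(M(J_h))$ by Lemma \ref{lift}.

Next we compute the ranks. The sheaf $u^*\cH_\chi$ on $C_i$ is tame and has
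no global invariants. Its inertia invariants have codimension one at each zero
of $u(u+1)$, and codimension zero or two at each pole of $u$. Hence
$$
\dim M_{i,\chi}=2(2g(C_i)-2)+Z_i+2Z'_{i,\chi},
$$
where $Z_i$ is the number of distinct zeroes of $u(u+1)$ on $C_i$ and
$Z'_{i,\chi}\geq0$. There are no such zeroes over $S$. Over the points $b_j$
the only one is the double zero $P_i$, because $\gamma$ separates the points of
these fibers. A multiple zero at a given point over $B^0$ imposes two
conditions on $h$, so for general $h$ all zeroes over $B^0$ are simple.
Therefore $Z_i=2\deg(u|_{C_i})-1$, and $\dim M_{i,\chi}$ is odd and large.

Choose $k_0$ such that all data, including $\zeta_n$, the $C_i$ and the $P_i$,
are defined over it. Let $H_\chi$ be the trace function of $j_*\cH_\chi$. It
is real, because $\cH_\chi$ is pure and self-dual up to a Tate twist. Put
$$
\tau_{i,\chi}(x,a)=q^{-1/2}\sum_{P\in C_i(k_1),\;P\mapsto x}H_\chi(\gamma(P)a).
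$$
Condition (a) of \ref{fam} is the trace formula. Condition (b) follows from
Lemma \ref{H} iii), since the stalk of $j_*\cH_\chi$ at $\infty$ is zero.
For $c\neq0$, the pull-back of $\cH_\chi$ by $a\mapsto ca$ is geometrically
irreducible. It determines $c$, by its singular points, and $\chi^{\pm1}$, by
its monodromy at $\infty$. So the orthogonality relations give
$$
\sum_{a\in k_1}H_\chi(ca)H_{\chi'}(c'a)
=\delta_{cc'}\delta_{\chi\chi'}\,q^2+O(q^{3/2}),
$$
uniformly in $c,c'\in k_1^*$. As $\gamma$ separates the points of each fiber
over $B^0$, and $C_i$ has $q+O(q^{1/2})$ rational points, condition (c)
follows. So the family is good.

Take $h$ as in Proposition \ref{steer}, and let $k_2\subset k_4$ be the
extensions of degree $2$ and $4$ of its residue field. We apply \ref{GZ} to
$$
J=J_d(u),\qquad L=k_2(C_i),\qquad L'=k_4(C_i),\qquad\infty=P_i,\qquad\omega=1.
$$
The reduction at $P_i$ is split toric by \ref{Jd}, and $P_i$ is inert in $L'$
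because it has degree one. By Proposition \ref{steer} i), the $L$-function
over $L'$ has a simple zero for each embedding of the real field. So
$J_d(u)(L')\otimes\QQ$ is a non-zero vector space over that field. After
tensoring with $\Qlb$ it has a non-zero component for every $\chi$ of order
$d$. Thus the image of $\kappa\otimes\Qlb$ contains a non-zero
$\phi_h^4$-fixed vector of each $M_{i,\chi}$. By Proposition \ref{steer},
$\xi_h$ is zero in $H^1(F,J_h)$.
\qed

\subsection{Theorem}\label{main}
Let $K$ be $\Fb_2(x,y)$ or a finite purely inseparable extension of this
field. Then every central division algebra over $K$ is cyclic.

\pf
By \ref{cyc} it suffices to show that each class of prime power order $n$ is
cyclic. If $n$ is a power of two, this is Proposition \ref{ppart}. If $n$ is
odd, we may assume that $K=\Fb_2(x,y)$, by \ref{insep}. By Proposition
\ref{odd} the class is then split by a root of $T(t)=h/A(y)$, and Lemma
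\ref{dih} shows that it is a symbol of degree $n$.
\qed

\subsection{Corollary}
Let $X$ be a K3 surface of Picard number $22$ over $\Fb_2$. Then every
central division algebra over the function field of $X$ is cyclic.

\pf
By \cite{Sh}, $X$ is birational to a purely inseparable double plane
$w^2=G(x_0,x_1,x_2)$, with $G$ of degree six.
\qed

\section{Remarks on complex K3 surfaces}\label{cx}

\subsection{}
Section \ref{tors} relies on Frobenius and has no counterpart over $\CC$.
For isotrivial fibrations one can instead compare the torsion of the generic
fiber with the torsion of a torus. The orders $2,3,4,6$ of the automorphism
groups involved also occur in a cyclicity theorem of Rowen and Saltman for
semidirect products \cite{RS2}, of which the argument below is a variant.

\subsection{Lemma}\label{torus}
Let $G\subset SL(2,\ZZ)$ be a finite group, acting on the torus
$\TT_0=(\CC^*)^2$ with coordinates $x,y$. Then there are $G$-invariant
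rational functions $f,g$ such that $(f,g)_N=(x,y)_N$ in $Br(\CC(x,y))$ for
all $N$.

\pf
Choose a smooth projective $G$-equivariant toric compactification of
$\TT_0$. As $G$ is a group of rotations, it acts freely on the boundary. It
preserves the form $\Omega=d\log x\wedge d\log y$. So the minimal resolution
of the quotient is a rational surface on which $\Omega$ has no zeroes and has
simple poles along a cycle of rational curves. Such a pair has a toric model
(\cite{GHK}, Prop.\ 1.3). Thus $\Omega=c\,d\log f\wedge d\log g$ with $f,g$
invariant. Comparing residues at a node of the boundary gives $c=\pm1$, and we
may assume $c=1$. The tame symbols of $\{f,g\}-\{x,y\}$ then have zero
logarithmic derivative, so they are constant. Hence $(f,g)_N-(x,y)_N$ is
unramified on $\PP^2$, and therefore zero.
\qed

\subsection{Theorem}\label{iso}
Let $X\rightarrow B$ be a complex elliptic surface with constant
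$j$-invariant. Then every class in $Br(X)$ is cyclic.

\pf
Let $K=\CC(X)$. The generic fiber $E$ is the twist of a constant curve $E_0$
by an extension $F'/F$ with group $G\subset{\rm Aut}(E_0)$, of order $m$.
Put $K'=KF'$, and let $\TT$ be the corresponding twist of
$\TT_0=H_1(E_0,\ZZ)\otimes\CC^*$. Then $\TT[N]\cong E[N]$, compatibly for
all $N$.

Let $\alpha\in Br(X)$ have order $n$ and put $N=mn$. The group $H^1(F,E)$ is
divisible, so $\alpha=m\beta$ with $\beta\in Br(E)$ and $N\beta=0$. We have
$\beta=\xi\cup\delta$, where $\xi\in H^1(F,E[N])$, the class
$\delta\in H^1(K,E[N])$ is the Kummer class of the generic point of $E$, and the
cup product uses the Weil pairing (cf.\ \cite{Sk}, 4.1). Both $\xi$ and
$\delta$ lift along $m:E[mN]\rightarrow E[N]$, and $H^1(K,\TT)$ is killed by
$m$. So $\xi+\delta$ is the Kummer class of a point $\theta\in\TT(K)$.
Multiplying by an $N$-th power, we can move $\theta$ into any given dense open
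subset of $\TT$.

Over $K'$ we can write $\xi=(\xi_1,\xi_2)$ and $\delta=(\delta_1,\delta_2)$.
The $\xi_i$ come from $F'$ and the $\delta_i$ from $\CC(E_0)$, so
$\xi_1\cup\xi_2=\delta_1\cup\delta_2=0$ by Tsen's theorem. Thus
$$
(x(\theta),y(\theta))_N=\xi_1\cup\delta_2-\xi_2\cup\delta_1=\pm\beta_{K'}.
$$
With $f,g$ as in Lemma \ref{torus}, the elements $f(\theta),g(\theta)$ lie in
$K$. The class $\beta\mp(f(\theta),g(\theta))_N$ is split by $K'$, hence it is
killed by $m$. Therefore $\alpha=\pm(f(\theta),g(\theta))_n$.
\qed

\subsection{Example}
Theorem \ref{iso} applies to the nine dimensional family of K3 surfaces
$y^2=x^3+g_{12}(t)$, and to the Kummer surfaces of products of elliptic
curves. Amitsur \cite{Am} proved that the Severi-Brauer varieties of two
cyclic algebras of the same degree are birational iff the algebras generate
the same subgroup of the Brauer group. On a K3 surface $X$, the subgroup
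generated by $\alpha$ corresponds to the sublattice
$T_{\langle\alpha\rangle}=\ker(\alpha:T_X\rightarrow\QQ/\ZZ)$ of the
transcendental lattice studied in \cite{vG}. So for the surfaces above, this
sublattice and the birational type over $X$ of the minimal Severi-Brauer
variety of $\alpha$ determine each other.

\end{document}
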